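\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[british]{babel}

\theoremstyle{plain}
\newtheorem{introthm}{Theorem}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\newtheorem{notass}[thm]{Notation and Assumptions}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\pp}{\mathfrak p}
\newcommand{\qq}{\mathfrak q}
\newcommand{\rr}{\mathfrak r}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\calB}{\mathcal B}
\newcommand{\calD}{\mathcal D}
\newcommand{\calO}{\mathcal O}
\newcommand{\calT}{\mathcal T}
\newcommand{\lm}{{\vdash}}
\newcommand{\rmk}{{\dashv}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}
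\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\mk}{mark}
\DeclareMathOperator{\win}{win}

\title{Hilbert's Tenth Problem over $\Z_p$-extensions\\ of imaginary quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $F$ be an imaginary quadratic field, and let $p$ be an odd prime that splits in $F$ and does not divide its class number. Let $L$ be the $\Z_p$-extension of $F$ that is ramified at only one prime above $p$. We prove unconditionally that Hilbert's Tenth Problem has a negative answer over the field $L$, and over every subring with field of fractions $L$. More precisely, arithmetic has a Diophantine model over $L$. The model lives on the torsion points of an abelian variety, and computations are recorded by quadratic residue symbols along their Galois orbits.
\end{abstract}

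\section*{Introduction}

\paragraph{Fields of algebraic numbers}
Julia Robinson proved that $\Z$ is first-order definable in every number field \cite{Rob49,Rob59}. Cornelissen and Shlapentokh \cite{CS} used elliptic curves to bring the number of universal quantifiers down to one or two in certain large subrings of number fields. The goal behind such results is to interpret arithmetic with no universal quantifier, and to do so in the field itself. This gives a negative answer to Hilbert's Tenth Problem over the field. Here we reach that goal for a classical family of fields of infinite degree over $\Q$.

\paragraph{Recent developments}
(a) Koymans and Pagano \cite{KP}, and independently Alp\"oge, Bhargava, Ho and Shnidman \cite{ABHS}, proved that $\Z$ is Diophantine in the ring of integers of every number field.

(b) OpenAI \cite{OAI} announced the negative answer over $\Q$. Diophantine definitions of $\Z$ in $\Q$ followed; see \cite{BB1,Sun}.

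(c) Bhargava and Burungale \cite{BB2} proved that $\Z$ is Diophantine in every totally real number field. They use a height bound that comes from Hilbert modular forms and depends on the field. For number fields with a complex place, the results of \cite{BB2,PV} assume the $abc$ conjecture.

(d) In infinite degree there are results for rings. For example, $\Z$ is Diophantine in the ring of integers of any abelian field with finitely many ramified primes \cite[Theorem 1.10]{MRS}. For fields of infinite degree, the familiar results go the other way: the fields of all algebraic numbers, of real algebraic numbers and of totally real numbers \cite{FHV} are decidable. One can of course build a non-recursive set into a field, say by adjoining the square roots of the primes in that set. Apart from such constructions, we know of no earlier unconditional negative answer for a field of algebraic numbers that has infinite degree, or that has no real embedding.

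\paragraph{Main results}
The fields in our first theorem have both of these properties. They are the ``split prime'' towers of Iwasawa theory.

\begin{introthm}\label{thm:main}
Let $F$ be an imaginary quadratic field. Let $p=\pp\bar\pp$ be an odd prime that splits in $F$ and does not divide the class number of $F$. Let $L$ be the $\Z_p$-extension of $F$ unramified outside $\pp$. Then no algorithm decides whether a polynomial with coefficients in $\Z$ has a zero in $L$. The same holds for every subring of $L$ with field of fractions $L$.
\end{introthm}

In particular this covers all the large rings of $L$, whatever set of primes is inverted. An explicit example is the field generated over $\Q(i)$ by the $(1+2i)$-power torsion points of $y^2=x^3-(1+2i)x$; see Remark \ref{rem:example}. Theorem \ref{thm:main} is deduced from a general criterion.

\begin{introthm}\label{thm:crit}
Let $K$ be a number field, and let $L/K$ be a Galois extension whose finite subextensions all have odd degree. Suppose that there are abelian varieties $A$ and $B$ over $K$ such that
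\begin{enumerate}
\item $A(L)$ is the direct sum of a finite group and an infinite $\ell$-primary torsion group, for some prime $\ell$;
\item $B(L)$ is infinite and finitely generated.
\end{enumerate}
Then there are a Diophantine subgroup $\calT\subseteq A(L)$ and a surjection $\nu:\calT\to\N$ such that
\[
\{(T_1,\dots,T_k)\in\calT^k:\ (\nu(T_1),\dots,\nu(T_k))\in R\}
\]
is Diophantine over $L$ for every recursively enumerable $R\subseteq\N^k$.
\end{introthm}

Taking for $R$ the graphs of equality, addition and multiplication gives a Diophantine model of arithmetic, in which each number is represented by a class of points. We do not prove that $\Z$ is a Diophantine \emph{subset} of $L$. Nor do we settle the problem for the finite layers of $L$, since our solutions lie in layers of unbounded degree.

\paragraph{The method}
If $T$ is a torsion point, suitable multiples $m_1T$ and $m_2T$ are Galois conjugates of $T$. So although the Galois action is not given in the language of rings, we can apply it to any rational function of $T$. Impose a condition on $T$, $m_1T$ and $m_2T$ at all primes above a prime $\qq$ of $K$. Seen from one of these primes, the same condition then holds at every point $m_1^im_2^jT$. These points form a periodic grid, and quadratic residue symbols colour this grid in any way we wish. Thus finitely many equations describe a computation of unbounded length. No height bound is needed, and none of the results in (a)--(d) is used.

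Several ingredients are borrowed. Points whose field of definition is controlled, together with quotients of formal parameters, are used as in \cite{Po02} and \cite{CS}. The use of ternary forms goes back to \cite{Rob49}, and that of variable quaternion algebras follows \cite{Po09}. Section \ref{sec:tm} is a variant of the usual simulation of machines by tilings; compare \cite{Kari}. Residue symbols were used to code arbitrary finite sets by Duret \cite{Dur}. The descent in Section \ref{sec:descent} is that of Coates and Wiles \cite{CW}. What appears to be new is the use of Galois orbits of torsion points as the grid.

\section{Abelian Varieties and a Dense Set of Constants}

This section extracts two Diophantine sets from the hypotheses of Theorem \ref{thm:crit}. The Galois group acts on the first by known multiplications, and it fixes the second.

\begin{notass}\label{not:main}
The following conventions hold until the end of Section \ref{sec:model}.
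\begin{itemize}
\item $K,L,A,B,\ell$ are as in Theorem \ref{thm:crit}. After enlarging $K$ inside $L$, we assume that $B(L)=B(K)$.
\item A \emph{layer} is a finite Galois extension $K'$ of $K$ inside $L$.
\item ``Diophantine'' means existentially definable over $L$ with coefficients in $K$. Since $L$ is a field that is not algebraically closed, such a set is the projection of the zero set of one polynomial.
\item We fix projective embeddings of $B$ and of $A\subseteq\PP^d$, and represent points by homogeneous coordinates. The group laws are then Diophantine.
\item $\calT=N\cdot A(L)$, where $N\geq 1$ kills the finite summand of $A(L)$. This is an infinite $\ell$-primary Diophantine group.
\item By Bogomolov's theorem \cite{Bog}, the image of $\Gal(\bar K/K)$ in the automorphism group of the $\ell$-adic Tate module of $A$ contains the scalars $1+\ell^t\Z_\ell$ for some $t\geq 2$. We put $m_1=1+\ell^t$ and $m_2=1+2\ell^t$.
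\item For $T\in\calT$, we define $\nu(T)$ by requiring that $\ell^{\nu(T)}$ be the least $i>0$ with $(m_1m_2)^iT=T$.
\end{itemize}
\end{notass}

\begin{lem}\label{lem:torsion}
\begin{enumerate}
\item For each $(i,j)\in\Z^2$, some element of $\Gal(L/K)$ acts on $\calT$ as multiplication by $m_1^im_2^j$.
\item The map $\nu:\calT\to\N$ is well defined and surjective.
\item For every $\rho$ there is $T_0\in\calT$ such that the points $m_1^im_2^jT_0$ with $|i|,|j|\leq\rho$ are distinct.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) follows from the choice of $t$. The group $\calT$ is infinite and $A[\ell^n]$ is finite, so $\calT$ has points of order $\ell^n$ for every $n$. For such a point, $\nu(T)=\max(0,n-\ord_\ell(m_1m_2-1))$. This proves (2). The integers $m_1,m_2>1$ are coprime, so the numbers $m_1^im_2^j$ are distinct. Finitely many of them remain distinct modulo $\ell^n$ for large $n$, which gives (3).
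\end{proof}

\begin{prop}[constants]\label{prop:const}
There is a Diophantine set $\calD\subseteq K$ that is dense in $\prod_{v\in V}K_v$ for every finite set $V$ of primes of $K$.
\end{prop}
\begin{proof}
Some ratio of coordinates takes infinitely many values on $B(L)=B(K)$. These values form an infinite Diophantine set $\calD_0\subseteq K$. Let $z_1,\dots,z_g\in K(B)$ be local parameters at the origin, and for $s\in\calD_0$ put $Z_s=\sum_i s^{i-1}z_i$. Let $\calD_1\subseteq K$ be the Diophantine set of all quotients $Z_s(P')/Z_s(P'')$ that are defined, with $s\in\calD_0$ and $P',P''\in B(L)$.

Fix $V$. Choose $P\in B(K)$ of infinite order that lies, for every $v\in V$, in the image of the $v$-adic exponential map. For integers $m$ tending $v$-adically to $0$ we have
\[
z_i(mP)=m\,l_{i,v}+O(|m|_v^2),
\]
and the vector $(l_{i,v})_i$ is non-zero because $P$ has infinite order. All but finitely many $s\in\calD_0$ satisfy $\sum_i s^{i-1}l_{i,v}\neq0$ for every $v\in V$. For such an $s$ and any $n\in\Z$, the quotient $Z_s(n\,m!\,P)/Z_s(m!\,P)$ tends to $n$ at every $v\in V$ as $m\to\infty$. So the closure of $\calD_1$ in $\prod_{v\in V}K_v$ contains $\Z$.

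Let $(\omega_i)$ be a basis of $K$ over $\Q$. Let $\calD$ consist of the elements $\delta^{-1}\sum_i\delta_i\omega_i$ with $\delta,\delta_i\in\calD_1$ and $\delta\neq0$. Its closure contains $K$, and weak approximation finishes the proof.
\end{proof}

\section{Quadratic Forms and Conditions at Variable Primes}

Next we show how to impose conditions on square classes at all primes of a variable finite set, and how to force that set to be non-empty.

\begin{notation}
\begin{itemize}
\item $S$ is a finite set of primes of $K$ containing those above $2\ell$, outside which the closure of $A$ in $\PP^d$ is an abelian scheme.
\item $\beta\in O_K$ is totally positive, is a square in $K_v$ for all $v\in S$, and generates a prime ideal $\rr\notin S$. It exists by Dirichlet's theorem for ray classes.
\item $q_b(x_1,x_2,x_3)=\beta x_1^2+bx_2^2-\beta b x_3^2$.
\item For a layer $K'$ and $b\in K'^\times$, we let $\Delta(b)$ be the set of primes of $K'$, not above $\rr$, at which the quaternion algebra $(\beta,b)$ ramifies.
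\end{itemize}
\end{notation}

The algebra $(\beta,b)$ splits at the infinite places and above $S$. Hence $\fQ\in\Delta(b)$ if and only if $\fQ$ is not above $S\cup\{\rr\}$, $\beta$ is a non-residue modulo $\fQ$, and $\ord_\fQ b$ is odd. For such $\fQ$ the four square classes of $K'_\fQ$ are those of $1,\beta,b,\beta b$.

Since $K'/K$ is Galois of odd degree, all its ramification indices and residue degrees are odd, and an odd number of primes lie above each prime of $K$. In particular, $\beta$ has odd order at the primes above $\rr$. Also, if $b\in K$, then $\Delta(b)$ consists of all primes of $K'$ above the corresponding set for $K$.

We shall use the following standard facts. At a place where $(\beta,b)$ splits, $q_b$ represents everything. At a place where it ramifies, the non-zero values of $q_b$ are exactly the non-squares. By Hasse--Minkowski, $y\in K'^\times$ is therefore a value of $q_b$ over $K'$ if and only if $y$ is a non-square at every ramified place.

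A \emph{square condition} on non-zero elements $u_1,\dots,u_n$ is a Boolean combination $\Phi$ of the statements ``$u_i$ is a square''. It is true or false in each completion.

\begin{lem}\label{lem:all}
For every square condition $\Phi$ there is an existential formula $[\Phi]_b$ in the variables $b,u_1,\dots,u_n$ with the following properties, for every layer $K'$ and all $b,u_i\in K'^\times$.
\begin{enumerate}
\item If $[\Phi]_b$ holds in $K'$, then $\Phi$ is true at every $\fQ\in\Delta(b)$.
\item The converse holds if $b$ is a unit at the primes above $\rr$.
\end{enumerate}
\end{lem}
\begin{proof}
At $\fQ\in\Delta(b)$, an element $u$ is a non-square if and only if one of $\beta u$, $bu$, $\beta bu$ is a square. Using conjunctive normal form, we may thus assume that $\Phi$ says ``at least one $u_i$ is a square''. We take for $[\Phi]_b$ the formula
\[
\exists y,x_1,x_2,x_3:\quad q_b(x_1,x_2,x_3)=\beta+w^2,\qquad
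w=\beta\,(b+b^{-1})\prod_{i}\Bigl(1-\frac{y^2}{u_i}\Bigr).
\]

Suppose that it holds, and let $\fQ\in\Delta(b)$. If $\ord_\fQ w<0$, then $\beta+w^2$ is a non-zero square at $\fQ$, which is impossible. So $\ord_\fQ w\geq0$. Since $\ord_\fQ(b+b^{-1})<0$, some factor $1-y^2/u_i$ has positive order. By Hensel's lemma, $u_i$ is a square at $\fQ$.

For the converse, choose $y$ by weak approximation. At each $\fQ\in\Delta(b)$ take it close to a square root of one of the $u_i$, and above $\rr$ take it close to $0$. Then $w$ is as small as we like on $\Delta(b)$, and $\ord w\geq\ord\beta$ above $\rr$. At all these primes $\beta+w^2$ lies in the square class of $\beta$, so it is a non-square. Hence it is a value of $q_b$.
\end{proof}

\begin{lem}\label{lem:some}
There is an existential formula $\calB(b)$ with the following properties, for every layer $K'$.
\begin{enumerate}
\item If $\calB(b)$ holds in $K'$, then $b$ is a unit at the primes above $\rr$, and $\Delta(b)\neq\emptyset$.
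\item For all but finitely many primes $\fQ$ of $K'$ modulo which $\beta$ is a non-residue, there is $b\in K'$ such that $\calB(b)$ holds in $K'$ and $\Delta(b)=\{\fQ\}$.
\end{enumerate}
\end{lem}
\begin{proof}
Fix a non-residue $b_0\in O_K$ modulo $\rr$. Fix $b_1\in O_K$ that is congruent to $b_0$ modulo $\rr$ and is a unit on $\Delta(b_0)$. Both algebras $(\beta,b_0)$ and $(\beta,b_1)$ ramify at all primes of $K'$ above $\rr$. Let $\calB(b)$ be the formula
\[
\exists w,x_1,x_2,x_3:\quad b=b_1(1+\beta w),\qquad q_{b_0}(x_1,x_2,x_3)=\beta+w^2.
\]
If it holds, then $w$ is integral above $\rr$, as in the previous proof. So $b$ is a non-residue at each prime above $\rr$, and $(\beta,b)$ ramifies there. The number of these primes is odd. Hilbert reciprocity gives $\Delta(b)\neq\emptyset$.

For (2), let $V$ consist of $\Delta(b_0)$ and the primes above $\rr$, and suppose that $\fQ\notin V$. The primes above $\rr$, together with $\fQ$, form a set of even cardinality on which $\beta$ is a non-square. By \cite[71:19 and 71:19a]{OM} there is $b$ such that $(\beta,b)$ ramifies exactly on this set. The algebras $(\beta,b)$ and $(\beta,b_1)$ have the same invariants on $V$, so $b_1/b$ is a local norm from $K'(\sqrt\beta)$ on $V$. After multiplying $b$ by a global norm, we may assume that it is as close to $b_1$ on $V$ as we like. Then $w$ is small on $V$, and $\beta+w^2$ is a value of $q_{b_0}$.
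\end{proof}

\section{From Turing Machines to Periodic Colourings}\label{sec:tm}

We need a simulation of machines that is sound for periodic colourings and uses only finitely many non-blank cells when the machine halts.

\begin{notation}
\begin{itemize}
\item $M$ is a deterministic Turing machine with tape cells $0,1,2,\dots$. Initially cell $i$ holds a vector $\iota_i\in\{0,1\}^k$, with $\iota_0=(1,\dots,1)$. The head starts on cell $0$, stays on the tape, and never returns to the initial state.
\item A \emph{colouring} with alphabet $\Sigma$ is a pair of maps $c:\Z^2\to\Sigma$ and $\iota:\Z^2\to\{0,1\}^k$. Its \emph{input} is the sequence $\iota_i=\iota(i,i)$, $i\geq0$. We only consider colourings with $\iota(0,0)=(1,\dots,1)$.
\item A \emph{window} is a map $\{0,1,2\}\times\{0,1\}\to\Sigma\times\{0,1\}^k$. The windows of a colouring are its restrictions to the translates of this rectangle.
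\end{itemize}
\end{notation}

\begin{lem}\label{lem:tm}
Given $M$, there are a finite alphabet $\Sigma$, with distinct symbols $\square$ (blank) and $\star$, and a set of \emph{admissible} windows, with the following properties.
\begin{enumerate}
\item Every window whose six symbols are blank is admissible.
\item If $M$ halts on the input of $\iota$, then there is $c$, blank outside a finite set, such that $c(0,0)=\star$ and all windows of $(c,\iota)$ are admissible.
\item If all windows of $(c,\iota)$ are admissible, $c(0,0)=\star$, and $c(0,n)=\star$ for some $n>0$, then $M$ halts on the input of $\iota$.
\end{enumerate}
\end{lem}
\begin{proof}
Describe the machine after $n$ steps by a word $w_n$ in the columns $-1,\dots,n+1$. It consists of a marker $\lm$, the contents of the cells $0,\dots,n$, and a marker $\rmk$. The scanned symbol is decorated with the state. We write $w_0=\lm\,\star\,\rmk$, so $\star$ occurs in no later word. Let $\Sigma$ consist of all these symbols and a new symbol $\square$, and extend $w_n$ by blanks. There is a function $f$ such that
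\[
w_{n+1}(i)=f\bigl(w_n(i-1),w_n(i),w_n(i+1),\iota(i,n+1)\bigr)\qquad(-1\leq i\leq n+2).
\]
Its last argument is used only when the second is $\rmk$, that is, to fill in the new tape cell $i=n+1$. We take $f(\rmk,\square,\cdot,\cdot)=\rmk$, whatever the last two arguments are. Admissibility is defined by four rules, each of which can be checked in a window.
\begin{itemize}
\item[(a)] The left neighbour of a non-blank symbol is blank if and only if that symbol is $\lm$. Its right neighbour is blank if and only if that symbol is $\rmk$.
\item[(b)] The left and right neighbours of $\star$ are $\lm$ and $\rmk$.
\item[(c)] If $c(i,j+1)\neq\square$, and $c(i-1,j)$ and $c(i,j)$ are not both blank, then $c(i,j+1)=f(c(i-1,j),c(i,j),c(i+1,j),\iota(i,j+1))$.
\item[(d)] The cell above a symbol decorated with a non-halting state is not blank.
\end{itemize}
Part (1) is clear. For (2), write the words $w_n$, up to the halting time, in the rows $n=0,1,\dots$, and leave everything else blank.

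For (3), suppose that $M$ does not halt. We claim that row $n$ contains $w_n$ in the columns $-1,\dots,n+1$. For $n=0$ this is (b). Assume it for $n$. By (a), the columns $-2$ and $n+2$ of row $n$ are blank. By (c), every non-blank cell of row $n+1$ in the columns $-1,\dots,n+2$ agrees with $w_{n+1}$. By (d) there is such a cell. Applying (a) repeatedly, to the left and to the right, we see that all these cells are non-blank. This proves the claim. Hence $c(0,n)\neq\star$ for all $n>0$, a contradiction.
\end{proof}

\section{From Colourings to a Diophantine Model}\label{sec:model}

We now prove Theorem \ref{thm:crit}. Fix a recursively enumerable set $R\subseteq\N^k$. Consider inputs in which the $r$-th entry of $\iota_i$ is $1$ exactly when $\ell^{n_r}$ divides $i$. Choose a machine $M$ that halts on such an input if and only if $(n_1,\dots,n_k)\in R$. It first finds the $n_r$ by scanning the tape, and then enumerates $R$. Apply Lemma \ref{lem:tm} to $M$.

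\begin{notation}\label{not:read}
We embed $A^{k+1}$ in projective space by the Segre map and write its points as $U=(U_0,\dots,U_k)$. A \emph{code} consists of the following data.
\begin{itemize}
\item Elements $\pi,e\in K^\times$.
\item Linear forms $\lambda_0$ and $\lambda_s$, for $s\in\Sigma\setminus\{\square\}$, with coefficients in $K$.
\item For $1\leq r\leq k$, an index $j_r\in\{0,\dots,d\}$ and elements $a_{r,0},\dots,a_{r,d}\in K$.
\end{itemize}
Let $x_{r,h}(U)$ be the $h$-th coordinate of $U_r$ divided by its $j_r$-th coordinate. Put
\[
y_s(U)=\frac{\lambda_s(U)}{\lambda_0(U)},\qquad
\mu_{r,h}(U)=1+(\pi+\pi^{-1})\bigl(x_{r,h}(U)-a_{r,h}\bigr)^2.
\]
Let $U\in\calT^{k+1}$ be defined over a layer $K'$, and suppose that these functions are defined and non-zero at $U$. The same is then true at all conjugates of $U$. By Lemma \ref{lem:torsion}, these include the points $m_1^im_2^jU$. For a prime $\fQ$ of $K'$ we make three definitions.
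\begin{itemize}
\item $\sym_\fQ(U)$ is the first $s$, in a fixed ordering, such that $y_s(U)$ is a square at $\fQ$. It is $\square$ if there is no such $s$.
\item $\mk_\fQ(U)\in\{0,1\}^k$ has $r$-th entry $1$ if and only if $\mu_{r,h}(U)$ is a square at $\fQ$ for all $h$.
\item $\win_\fQ(U)$ is the window $(i,j)\mapsto(\sym_\fQ,\mk_\fQ)(m_1^im_2^jU)$.
\end{itemize}
\end{notation}

Any statement about the symbol, mark or window of $U$ is a square condition on finitely many of the above function values. Since the code is defined over $K$, we have
\begin{equation}\label{eq:equiv}
\win_\fQ(\sigma U)=\win_{\sigma^{-1}\fQ}(U)\qquad\text{for all }\sigma\in\Gal(K'/K).
\end{equation}

\begin{lem}\label{lem:mark}
Suppose that $\fQ\in\Delta(\pi)$ and $\mk_\fQ(T)=(1,\dots,1)$. Let $U$ be a conjugate of $T$. Then the $r$-th entry of $\mk_\fQ(U)$ is $1$ if and only if $U_r=T_r$.
\end{lem}
\begin{proof}
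That entry depends only on $U_r$, which proves one direction. For the other, note that $\ord_\fQ(\pi+\pi^{-1})$ is negative and odd. So $\mu_{r,h}(U)$ has odd order unless $\ord_\fQ(x_{r,h}(U)-a_{r,h})>0$. If the entry is $1$, it follows that $\ord_\fQ(x_{r,h}(U)-x_{r,h}(T))>0$ for all $h$. Both coordinate vectors have $j_r$-th entry $1$, so $U_r$ and $T_r$ have the same reduction in $\PP^d$. As $\fQ$ is not above $S$, reduction is injective on $\ell$-power torsion.
\end{proof}

\begin{prop}\label{prop:formula}
Let $T_1,\dots,T_k\in\calT$. Then $(\nu(T_1),\dots,\nu(T_k))\in R$ if and only if there exist $T_0\in\calT$, $b\in L$, and a code whose field elements all lie in $\calD$, with the following properties. The functions $y_s$ and $\mu_{r,h}$ are defined and non-zero at $T=(T_0,\dots,T_k)$, and these three formulas hold in $L$:
\begin{gather}
\calB(b),\label{eq:c1}\\
\bigl[\,\pi/b\text{ is a square},\ e\text{ is not},\ \sym(T)=\star,\ \mk(T)=(1,\dots,1)\,\bigr]_b,\label{eq:c2}\\
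\bigl[\,e\text{ is a square, or }\win(T)\text{ is admissible}\,\bigr]_\pi.\label{eq:c3}
\end{gather}
\end{prop}

\begin{proof}
Define $\iota:\Z^2\to\{0,1\}^k$ by letting the $r$-th entry of $\iota(i,j)$ be $1$ if and only if $m_1^im_2^jT_r=T_r$. By the definitions of $\nu$ and $M$, the machine halts on the input of $\iota$ if and only if $(\nu(T_1),\dots,\nu(T_k))\in R$.

Assume first that the conditions hold. Choose a layer $K'$ containing the coordinates of $T$, the element $b$, and witnesses for \eqref{eq:c1}--\eqref{eq:c3}. By Lemma \ref{lem:some} there is a prime $\fQ\in\Delta(b)$. By \eqref{eq:c2} and Lemma \ref{lem:all}, $\ord_\fQ\pi$ is odd, so $\fQ\in\Delta(\pi)$. Moreover $e$ is a non-square at $\fQ$. Since $\pi$ and $e$ lie in $K$, the same is true of every conjugate $\sigma^{-1}\fQ$. By \eqref{eq:c3}, the window $\win_{\sigma^{-1}\fQ}(T)$ is admissible for every $\sigma$. By \eqref{eq:equiv} and Lemma \ref{lem:torsion}(1), so is $\win_\fQ(m_1^im_2^jT)$ for every $(i,j)\in\Z^2$.

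Put $c(i,j)=\sym_\fQ(m_1^im_2^jT)$. Lemma \ref{lem:mark} gives $\mk_\fQ(m_1^im_2^jT)=\iota(i,j)$. So all windows of $(c,\iota)$ are admissible, and $c(0,0)=\star$. As $T$ is a torsion point, $m_2^nT=T$ for some $n>0$, whence $c(0,n)=\star$. By Lemma \ref{lem:tm}(3), $M$ halts.

Now assume that $M$ halts. We construct the witnesses in four steps.

\emph{Step 1: the orbit.} Let $c$ be given by Lemma \ref{lem:tm}(2), and suppose that it is blank outside the box $|i|,|j|\leq\rho$. Choose $T_0$ so that the points $m_1^im_2^jT_0$ with $|i|,|j|\leq\rho+4$ are distinct. Let $K'$ be a layer over which $T$ is defined, and let $\calO$ be the Galois orbit of $T$. It is stable under multiplication by $m_1$ and $m_2$.

Give the point $m_1^im_2^jT$ the symbol $c(i,j)$ if $|i|,|j|\leq\rho$, and give all other points of $\calO$ the symbol $\square$. Give $U\in\calO$ the mark whose $r$-th entry is $1$ exactly when $U_r=T_r$. Then the window at each $U\in\calO$ is admissible. Indeed, either all its symbols are blank, or $U=m_1^im_2^jT$ with $|i|,|j|\leq\rho+2$. In the second case it is a window of $(c,\iota)$.

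\emph{Step 2: the prime.} Choose linear forms $\lambda_0,\lambda$ over $K$ such that $x=\lambda/\lambda_0$ is defined and injective on $\calO$. The field $K'$ has odd degree over $K$, so it does not contain $\sqrt\beta$. By Chebotarev's theorem, infinitely many primes $\qq$ of $K$ split completely in $K'$ and have $\beta$ as a non-residue. Take one of large norm $q$, and a prime $\fQ$ above it. We may assume that the values $x(U)$, $U\in\calO$, are integral and distinct modulo $\fQ$, and that Lemma \ref{lem:some}(2) applies to $\fQ$. Note that $K'_\fQ=K_\qq$.

Let $m=\#\calO$. By Weil's bound for character sums, each prescribed pattern of quadratic characters of the $m$ elements $x(U)-\gamma$ is realised by $2^{-m}q+O(m\sqrt q)$ residues $\gamma$ modulo $\qq$. So for large $q$ and each $s\neq\square$ there is $\gamma_s\in O_K$ with the following property: $x(U)-\gamma_s$ is a non-zero square modulo $\fQ$ if $U$ has symbol $s$, and a non-residue otherwise. Put $\lambda_s=\lambda-\gamma_s\lambda_0$. Using Proposition \ref{prop:const}, replace the coefficients of $\lambda_0$ and of the $\lambda_s$ by $\qq$-adically close elements of $\calD$. Then $\sym_\fQ(U)$ is the symbol assigned to $U$ in Step 1, for every $U\in\calO$.

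\emph{Step 3: the remaining data.} Choose $b\in K'$ satisfying $\calB(b)$, with $\Delta(b)=\{\fQ\}$. Choose $\pi\in\calD$ close to $b$ in $K_\qq=K'_\fQ$ and close to $1$ at $\rr$. Then $\fQ\in\Delta(\pi)$. Next choose $e\in\calD$ close to $\beta$ at $\qq$, and close to $1$ at the finitely many other primes of $K$ below $\Delta(\pi)$. Finally choose $j_r$ so that the $j_r$-th coordinate of $T_r$ is non-zero. Choose $a_{r,h}\in\calD$ so close to $x_{r,h}(T)$ at $\fQ$ that every $\mu_{r,h}(T)$ is congruent to $1$ modulo $\fQ$. By Lemma \ref{lem:mark}, $\mk_\fQ(U)$ is the mark assigned to $U$ in Step 1.

\emph{Step 4: verification.} Both $b$ and $\pi$ are units above $\rr$, so Lemma \ref{lem:all}(2) applies. The condition in \eqref{eq:c2} is true at $\fQ$, the only prime of $\Delta(b)$. A prime of $\Delta(\pi)$ above $\qq$ has the form $\sigma^{-1}\fQ$. There the window of $T$ is admissible, by \eqref{eq:equiv} and Step 1. At every other prime of $\Delta(\pi)$, the element $e$ is a square. Hence \eqref{eq:c3} holds.
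\end{proof}

The condition in Proposition \ref{prop:formula} is existential: the choice of the $j_r$ is a finite disjunction, and only the six fixed multiples of $T$ in one window occur. Together with Lemma \ref{lem:torsion}(2), this proves Theorem \ref{thm:crit}.

\section{Descent Computation}\label{sec:descent}

It remains to find $A$ and $B$ for the fields of Theorem \ref{thm:main}. Both will have complex multiplication.

\begin{notass}
From now on $F,p,\pp,L$ are as in Theorem \ref{thm:main}.
\begin{itemize}
\item $F_n$ is the subfield of $L$ of degree $p^n$ over $F$. We identify $F_\pp$ with $\Q_p$.
\item Ideles act on abelian extensions by the Artin map, normalised so that uniformisers give arithmetic Frobenius elements.
\item For a finite abelian extension $K/F$, we let $X_K$ be the Galois group of the maximal abelian pro-$p$ extension of $KL$ unramified outside $\pp$.
\item A \emph{Hecke character} is a homomorphism $\varepsilon$ with open kernel, from the finite ideles of $F$ to the multiplicative group of a field containing $F$, such that $\varepsilon(\alpha)=\alpha$ for $\alpha\in F^\times$. Its values generate a CM field $E_\varepsilon\supseteq F$.
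\end{itemize}
\end{notass}

Since $p$ does not divide the class number, class field theory shows that $L$ is the \emph{maximal} abelian pro-$p$ extension of $F$ unramified outside $\pp$. It also shows that $L/F$ is totally ramified at $\pp$, and that there is an isomorphism $\kappa:\Gal(L/F)\to1+p\Z_p$ with $\kappa(u)=u^{-1}$ for $u\in1+p\Z_p\subset F_\pp^\times$.

We recall the facts needed from the theory of complex multiplication; see \cite[Theorem 6]{Shi}, \cite[\S7]{ST} and \cite[\S2.5]{CCO}.

\begin{thm}\label{thm:cm}
For every Hecke character $\varepsilon$ there is an abelian variety $A_\varepsilon$ over $F$, of dimension $[E_\varepsilon:F]$, on which the ring of integers of $E_\varepsilon$ acts over $F$, with the following properties.
\begin{enumerate}
\item For each rational prime $q$, an idele $s$ acts on the $q$-adic Tate module as $\varepsilon(s)s_q^{-1}$, where $s_q\in(F\otimes\Q_q)^\times$.
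\item $A_\varepsilon$ has potentially good reduction everywhere. Over a finite extension $K/F$ it has good reduction at $v$ if and only if $\varepsilon\circ N_{K/F}$ is trivial on the units at $v$.
\item Each $\alpha\in O_F$ acts on the Lie algebra as the scalar $\alpha$. \qed
\end{enumerate}
\end{thm}

Put $\varepsilon_0(s)=\kappa(s)s_\pp\in\Q_p^\times$. This is a Hecke character, trivial on the units at all primes other than $\pp$. The inclusion $E_{\varepsilon_0}\subset\Q_p$ determines a prime $\fP_0$ above $\pp$. The Galois group acts on $A_{\varepsilon_0}[\fP_0^\infty]$ through $\kappa$, so these points are defined over $L$.

\begin{lem}\label{lem:iwasawa}
We have $X_F=0$. For every finite abelian $K/F$, the module $X_K$ is finitely generated and torsion over $\Z_p[[\Gal(KL/K)]]$.
\end{lem}
\begin{proof}
The coinvariants of $X_F$ under the procyclic group $\Gal(L/F)$ form the Galois group over $L$ of the maximal abelian pro-$p$ extension of $F$ unramified outside $\pp$. That extension is $L$, so $X_F=0$ by Nakayama's lemma. The second assertion is the well-known consequence of the $\pp$-adic Leopoldt conjecture for abelian extensions of $F$, which holds by Brumer's work \cite{Bru}; see \cite{Gr} or \cite[Chapter III]{dS}.
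\end{proof}

\begin{prop}\label{prop:rank}
Let $\varepsilon$ be a Hecke character.
\begin{enumerate}
\item The prime-to-$p$ torsion of $A_\varepsilon(L)$ is finite.
\item The rank of $A_\varepsilon(F_n)$ is bounded independently of $n$. It is zero if $\varepsilon=\varepsilon_0$.
\end{enumerate}
\end{prop}
\begin{proof}
The residue field of $L$ above $\pp$ is finite, and it stays finite in a finite extension over which $A_\varepsilon$ has good reduction. Reduction is injective on prime-to-$p$ torsion, which proves (1).

For (2), write $E=E_\varepsilon$ and choose a prime $\fP$ of $E$ above $\pp$. If $\varepsilon=\varepsilon_0$, take $\fP=\fP_0$. The quotient $\theta=\varepsilon/\varepsilon_0$, with values in $E_\fP^\times$, is an idele class character of finite order. Let $K/F$ be the abelian extension that it cuts out. By Theorem \ref{thm:cm}, $A_\varepsilon$ has good reduction over $K$ outside $\pp$, and $\Gal(\bar K/K)$ acts on
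\[
W=A_\varepsilon[\fP^\infty]\cong E_\fP/O_{E,\fP}
\]
through $\kappa$.

Let $r$ be the dimension of $A_\varepsilon(KF_n)\otimes\Q$ over $E$. The Kummer map embeds $(E_\fP/O_{E,\fP})^r$ in $H^1(KF_n,W)$. The kernel of restriction to $KL$ is
\[
H^1(\Gal(KL/KF_n),W)=W/(\kappa(\gamma)-1)W=0,
\]
where $\gamma$ is a topological generator; here we use that $W$ is divisible and $\kappa(\gamma)\neq1$. Let $\varpi\in O_F$ generate a positive power of $\pp$. By Theorem \ref{thm:cm}(3), multiplication by $\varpi$ is \'etale on the abelian scheme at every prime of $K$ not above $\pp$. So division by powers of $\varpi$ gives extensions unramified outside $\pp$, and the Kummer classes are unramified outside $\pp$. We obtain an embedding
\[
(E_\fP/O_{E,\fP})^r\hookrightarrow\Hom(X_K,W).
\]
By Lemma \ref{lem:iwasawa}, this gives $r\leq\dim_{\Q_p}(X_K\otimes\Q_p)<\infty$. If $\varepsilon=\varepsilon_0$, then $K=F$ and $r=0$.
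\end{proof}

\begin{prop}\label{prop:B}
There is a Hecke character $\varepsilon$ such that $A_\varepsilon(L)$ is infinite and finitely generated.
\end{prop}
\begin{proof}
Let $\chi_F$ be the quadratic character of $F$ and $d_F$ its discriminant. There is a Hecke character whose theta series is a newform $f$ of weight $2$ with trivial nebentypus. If $O_F^\times\neq\{\pm1\}$, take the character of a CM elliptic curve over $\Q$. Otherwise, extend $\chi_F$ to a character $\eta$ of $(O_F/d_F)^\times$, and extend $(\alpha)\mapsto\eta(\alpha)\alpha$ to all ideals prime to $d_F$. Quadratic twists of $f$ are newforms of the same kind.

By \cite{BFH}, we may replace $f$ by a quadratic twist so that $L(f,1)\neq0$. By the same paper, there is then an imaginary quadratic field $F'$, in which $2$ and all primes dividing the level split, such that $L(f/F',s)$ has a simple zero at $s=1$. By \cite{GZ}, the modular abelian variety $J_f$ has infinitely many points over $F'$. After twisting once more if necessary, we may assume that $J_f(\Q)$ is infinite.

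Let $\varepsilon$ be the Hecke character of this $f$. Over $F$, the Tate module of $J_f$ is a sum of characters that all occur in the Tate module of $A_\varepsilon$. By Faltings' isogeny theorem \cite{Fal}, every simple factor of $J_f$ over $F$ is an isogeny factor of $A_\varepsilon$. Hence $A_\varepsilon(F)$ is infinite.

Since the nebentypus is trivial, $\varepsilon$ is ramified at the primes dividing $d_F$, and these do not divide $p$. Choose a unit $u$ at such a prime with $\zeta=\varepsilon(u)\neq1$. It acts trivially on $L$, and it acts as $\zeta$ on the $p$-power torsion of $A_\varepsilon$. So the $p$-power torsion of $A_\varepsilon(L)$ is killed by $\zeta-1$. With Proposition \ref{prop:rank}(1), this shows that the torsion subgroup of $A_\varepsilon(L)$ has finite order, say $w$.

Choose $n$ such that the rank of $A_\varepsilon(F_n)$ is maximal. For $P\in A_\varepsilon(L)$ and $\sigma\in\Gal(L/F_n)$, the point $\sigma P-P$ is torsion, so $\sigma(wP)=wP$. Thus $wA_\varepsilon(L)\subseteq A_\varepsilon(F_n)$, and $A_\varepsilon(L)$ is finitely generated.
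\end{proof}

\section{Proof of the First Main Theorem}

Take $K=F$, $\ell=p$ and $A=A_{\varepsilon_0}$. By Proposition \ref{prop:rank}, $A(L)$ is a torsion group with finite prime-to-$p$ part. It contains the infinite group $A[\fP_0^\infty]$. Take $B$ from Proposition \ref{prop:B}. Then Theorem \ref{thm:crit} applies, and its formulas have coefficients in some $F_n$. We may assume that $n\geq1$.

Let $R\subseteq\N$ be recursively enumerable but not recursive. Apply Theorem \ref{thm:crit} to $R$, to $\{0\}$, and to the graph of the successor function. From the three resulting formulas we can compute, for each $m$, a polynomial over $F_n$ that has a zero in $L$ if and only if there is $T\in\calT$ with $\nu(T)=m$ and $\nu(T)\in R$. This happens if and only if $m\in R$.

To obtain coefficients in $\Z$, replace a fixed generator of $F_n/\Q$ by a variable, subject to its minimal polynomial. We must check that the choice of a root in $L$ does not matter. The field $L$ has odd degree over $F$, so $F$ is its only quadratic subfield. Every embedding $F_n\to L$ therefore preserves $F$ and has image $F_n$. It fixes $\pp$, the only prime of $F$ that ramifies in $F_n$, so it is the identity on $F$. Hence it extends to an automorphism of $L$, as required. Finally, equations can be combined into one by the form $u^2-13v^2$, which is anisotropic over $L$. This proves the theorem for the field $L$.

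Now let $O$ be a subring with field of fractions $L$. The polynomial
\[
g(Y)=(Y^2-13)(Y^2-17)(Y^2-221)
\]
has a root modulo every positive integer, and no root in $L$. Every non-zero $x\in O$ is algebraic, so it divides a positive integer in $\Z[x]$. Therefore $x\neq0$ if and only if $xz=g(y)$ has a solution $y,z\in O$. Writing each variable over $L$ as a quotient of two variables over $O$ reduces the problem for $L$ to the problem for $O$. \qed

\begin{rem}\label{rem:example}
Let $F=\Q(i)$ and let $A$ be the curve $y^2=x^3-(1+2i)x$. For $P=(1,1-i)$, the duplication formula gives $x(2P)=-1=x([i]P)$ and $x(4P)=1$. So $P$ has order $5$ and generates $A[\pp]$ for a prime $\pp$ above $5$. The Galois action on $A[\pp^\infty]$ thus takes values in the torsion-free group $1+5\Z_5$. Inertia at any other prime has finite image, so it acts trivially. It follows that $L=F(A[\pp^\infty])$ and that $A$ has good reduction outside $\pp$, whence $\pp=(1+2i)$. For $B$ one may take $y^2=x^3-2x$, which has the point $(2,2)$ of infinite order. In this example the results on modular forms in Proposition \ref{prop:B} are not needed.
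\end{rem}

\begin{rem}
The class number hypothesis serves to show that $A(L)$ has rank zero. The criterion does not apply to cyclotomic $\Z_p$-extensions, because abelian varieties have finite torsion over those fields \cite{Rib}. We leave Hilbert's Tenth Problem over them open.
\end{rem}

\end{document}
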